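\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cmc}{{\sc cmc}}
\newcommand{\Flux}{\mathcal F}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[{\sc cmc} cylinders and annular ends in $\Sp^3$]
{On constant mean curvature cylinders and annular ends in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
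Every one-sided Alexandrov embedded constant mean curvature cylinder in the 3-sphere is a Delaunay cylinder. No assumption is made on finite type, curvature, conformal type or the Hopf differential. More generally, every annular end of a one-sided Alexandrov embedded constant mean curvature surface in the 3-sphere converges exponentially to a Delaunay cylinder.
\end{abstract}
\maketitle

\begin{center}
\sc Introduction
\end{center}

The ends of properly embedded surfaces of non-zero constant mean curvature (\cmc) in $\R^3$ have been understood since the late 1980s. By work of Meeks \cite{Mee} and of Korevaar, Kusner and Solomon \cite{KKS}, each annular end is asymptotic to a Delaunay surface, a non-compact example of finite topology has at least two ends, and an example with two ends is rotational. Meeks and Tinaglia \cite{MT} later weakened properness to completeness.

In the 3-sphere the analogous non-compact surfaces wind around a compact space, and are neither proper nor embedded. Kilian and Schmidt \cite{KS} proposed to study the one-sided Alexandrov embedded ones. These are the mean convex boundaries of complete 3-manifolds immersed in $\Sp^3$. Their main theorem says that such a \cmc\ cylinder is rotational if it is of finite type. This theorem was published by Hauswirth, Kilian and Schmidt \cite{HKS}, and is the closest predecessor of our work. It is shown there that finite type amounts to three conditions: the cylinder is conformally $\C/\tau\Z$, its Hopf differential is constant, and its curvature is bounded. The proof deforms a spectral curve of finite genus, and so depends on these conditions from the outset.

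For tori there is a second approach. Building on the non-collapsing estimate of Andrews \cite{And}, Brendle \cite{Br1} proved the Lawson conjecture by a maximum principle for a function of two points. Andrews and Li \cite{AL} proved the Pinkall--Sterling conjecture in this way, and Brendle \cite{Br2} extended the method to Alexandrov immersed tori. These proofs use compactness and the absence of umbilics. The underlying differential inequality for the inscribed radius is local, however. Niu \cite{Niu} has recently applied it, without curvature bounds, to properly embedded \cmc\ hypersurfaces of finite index in Euclidean space.

In this paper we remove the finite type hypothesis altogether. Theorem~\ref{thm:main} states that \emph{every one-sided Alexandrov embedded \cmc\ cylinder in $\Sp^3$ is a Delaunay cylinder}. Here a cylinder is any surface diffeomorphic to $\Sp^1\times\R$, and minimal surfaces are included. Theorem~\ref{thm:ends} states that \emph{every annular end of a one-sided Alexandrov embedded \cmc\ surface of arbitrary topology converges exponentially to a Delaunay cylinder}. In particular, a non-compact surface of finite topology in this class has bounded curvature and at least two ends (Corollary~\ref{cor:finite}). The sign condition on the mean curvature cannot be dropped (Remark~\ref{rem:sign}).

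Section~\ref{sec:cmc} collects formulas, and Section~\ref{sec:balls} gives the inequalities for the inscribed radius in the form we need. In Section~\ref{sec:type} we prove that annular ends of mean convex boundaries are conformally punctured discs. This does not require constant mean curvature. Its main ingredient is a maximum principle for the Lipschitz constant of a holomorphic function on the boundary, where distances are measured through the 3-manifold (Lemma~\ref{lem:lip}). In Section~\ref{sec:limits} we show that non-constant limits of injective conformal parametrizations with bounded gradient are Delaunay cylinders. This excludes bubbling and takes the place of a curvature estimate. The classification follows in Section~\ref{sec:class}.

\section{Conformal cmc immersions and Delaunay cylinders}\label{sec:cmc}

We fix notation, recall the flux, and record some properties of the rotational examples.

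\subsection{Structure equations and flux}
Let $F$ be an immersion of a surface into $\Sp^3\subset\R^4$, with metric $g$, unit normal $\nu$ and second fundamental form $A$. Then
\[
\nabla^2F=-gF+A\nu,\qquad d\nu=-dF\circ A .
\]
We write the principal curvatures as $\kappa_1=H+\lambda$ and $\kappa_2=H-\lambda$ with $\lambda\ge0$. The Gauss curvature is $K=1+H^2-\lambda^2$.

Let $H\geq0$ be constant. In a conformal coordinate $z=t+i\theta$ with $g=e^{2\omega}|dz|^2$ we have $F_{zz}=2\omega_zF_z+\frac12q\nu$. The {\bf Hopf differential} $q\,dz^2$ is holomorphic, and $|q|=\lambda e^{2\omega}$. Hence
\begin{equation}\label{eq:simons}
\Delta\log\lambda=2K\quad\mbox{where }\lambda>0 .
\end{equation}
Differentiating the complex bilinear identity $\langle F_z,F_z\rangle=0$ twice gives
\begin{equation}\label{eq:q}
q^2=4\langle F_{zz},F_{zz}\rangle=-4\langle F_{zzz},F_z\rangle .
\end{equation}
Since $\Delta F=-2(F-H\nu)$ and $A$ is symmetric, the $\Lambda^2\R^4$-valued form $(F-H\nu)\wedge *dF$ is closed. So the {\bf flux} (compare \cite{KKS}) of a closed curve $\gamma$ with unit conormal $\eta$,
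\[
\Flux(\gamma)=\int_\gamma(F-H\nu)\wedge\partial_\eta F,
\]
depends only on the homology class of $\gamma$. The normal component of a Killing field of $\Sp^3$ solves the Jacobi equation
\begin{equation}\label{eq:jacobi}
u_{tt}+u_{\theta\theta}+Vu=0,\qquad V=(2+|A|^2)e^{2\omega}.
\end{equation}

\subsection{Delaunay cylinders}
Write points of $\Sp^3\subset\C^2$ as $(\sin\alpha\,e^{i\vartheta},\cos\alpha\,e^{is})$. Then $\alpha$ is the distance from a great circle, the {\bf axis}, which spans the $e_3e_4$-plane. Consider a graph $\alpha=\alpha(s)\in(0,\frac\pi2)$ over $(s,\vartheta)\in\R\times\R/2\pi\Z$, with normal pointing towards the axis. It has constant mean curvature $H$ if and only if $\alpha$ solves a certain smooth autonomous equation $\alpha''=G(\alpha,\alpha')$. Let $\kappa$ be the principal curvature along the circles. By the Codazzi equation,
\[
I(\alpha,\alpha')=(\kappa-H)\sin^2\alpha=\frac{\sin\alpha\cos^2\alpha}{\sqrt{\cos^2\alpha+\alpha'^2}}-H\sin^2\alpha
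\]
is a first integral. The sets $\{I\ge a\}$ are compact for $a>0$. The only critical point of $I$ is a non-degenerate maximum with value $a_H=\frac12(\sqrt{1+H^2}-H)$. It is also the only equilibrium, and is given by $\cot2\alpha=H$. The level sets with $0<a<a_H$ are periodic orbits.

We call the graph with $I=a\in(0,a_H]$, and any congruent copy of it, a {\bf Delaunay cylinder} of {\bf weight} $a$. It bounds the complete immersed solid cylinder $\{\alpha\le\alpha(s),\ s\in\R\}$.

\begin{lemma}\label{lem:delaunay}
Let $F:\C\to\Sp^3$ be a conformal immersion with constant $H\ge0$ and constant $q\neq0$. Assume that $\lambda$ is constant along the curvature lines of $\kappa_1$. Then after an isometry and a complex linear change of $z$,
\begin{equation}\label{eq:standard}
F(t,\theta)=\bigl(\sin\alpha(t)\,e^{i\theta},\cos\alpha(t)\,e^{is(t)}\bigr)
\end{equation}
parametrizes a Delaunay cylinder. In this coordinate its weight is $a=|q|$, and:
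\begin{enumerate}
\item[(i)] $|s'|\ge a$ and $V\le2$.
\item[(ii)] The flux of a $\theta$-circle is $\pm2\pi a\,e_3\wedge e_4$.
\item[(iii)] If $\psi''+(V-1)\psi=0$, then $\psi\cos\theta$ and $\psi\sin\theta$ are normal components of Killing fields.
\end{enumerate}
\end{lemma}

\begin{proof}
Rotate $z$ so that the $\theta$-lines are the curvature lines of $\kappa_1$. Both fundamental forms are then independent of $\theta$, so $F(t,\theta)=e^{\theta X}F(t,0)$ with $0\ne X\in\mathfrak{so}(4)$. The vector $P=\kappa_1F+\nu$ satisfies $P_\theta=0$ and $P_t=\kappa_1'F+2\lambda F_t$. Thus $X$ annihilates the independent vectors $P$ and $P_t$. We may assume that they span the $e_3e_4$-plane. Since $F_t\perp F_\theta$, a rescaling of $z$ gives \eqref{eq:standard}.

Put $r=e^\omega=\sin\alpha$ and $a=|q|$, so that $\kappa_1=H+a/r^2$. In the orthonormal frame $(F,\nu,F_t/r)$ of $F_\theta^\perp$, the unit vector $(e^{i\theta},0)=-F_{\theta\theta}/r$ has coordinates $(r,-r\kappa_1,\omega')$. Hence $\nu$ points towards the axis, and $\omega'^2+r^2(1+\kappa_1^2)=1$. This gives $r<1$ and $V=2(1-2Ha-\omega'^2)\le2$.

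Taking determinants with this unit vector, we find that the $e_3\wedge e_4$-components of $F\wedge F_t$ and of $(F-H\nu)\wedge F_t$ are $\pm r^2\kappa_1$ and $\pm r^2(\kappa_1-H)=\pm a$. The first formula gives $|s'|\cos^2\alpha\ge a$. So $F$ is an entire graph, with $I=a$. The second gives (ii), because the $e_1\wedge e_2$-component vanishes and the mixed components have mean zero.

Finally, for $k=3,4$ the Killing fields $e_1\wedge e_k$ and $e_2\wedge e_k$ have normal components $r\langle P,e_k\rangle\cos\theta$ and $r\langle P,e_k\rangle\sin\theta$. The two functions $r\langle P,e_k\rangle$ have non-zero Wronskian. This proves (iii).
\end{proof}

\section{Inscribed balls of one-sided Alexandrov embeddings}\label{sec:balls}

In this section we derive differential inequalities for the curvature of the largest ball which touches the boundary at a given point.

\begin{definition}
A {\bf mean convex domain} is a connected complete Riemannian 3-manifold $N$ with smooth boundary $M\neq\emptyset$, together with a local isometry $f:N\to\Sp^3$, such that $M$ has mean curvature $H\ge0$ with respect to the inward normal $\nu$. If $M$ is connected, then $f$ is a {\bf one-sided Alexandrov embedding} in the sense of \cite{KS}. An {\bf annular end} is a closed subset of $M$ diffeomorphic to $\Sp^1\times[0,\infty)$.
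\end{definition}

We write $F=f|_M$, and $d$ for the distance in $N$. Closed bounded subsets of $N$ are compact. For $x\in M$ let $c(x)$ be the last time at which the inward normal geodesic from $x$ minimizes the distance to $M$, and let $p(x)$ be the point reached at this time. We use the following standard facts, see \cite[Section~3]{Sak}. The function $c$ is positive and continuous, and $c\le\arccot\kappa_1\le\frac\pi2$. If $c(x)<\arccot\kappa_1(x)$, then $p(x)$ has a second nearest point in $M$. The cut locus $p(M)$ is a null set, and the normal exponential map parametrizes its complement.

The {\bf inscribed ball} $B_x$ is the open ball of radius $c(x)$ about $p(x)$. It is disjoint from $M$. Since $f\circ\exp_{p(x)}$ is the exponential map of $\Sp^3$, the map $f$ sends $\overline{B_x}$ bijectively onto a closed round ball. By compactness $f$ is injective on a neighbourhood of $\overline{B_x}$.

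For the rest of this section let $M$ be connected, with constant $H$, and not a round sphere. We put
\[
\mu=\cot c-H\ \ge\ \lambda .
\]
Then $\mu>0$. Otherwise a sphere of mean curvature $H$ would touch $M$ from inside, and the maximum principle would force $q\equiv0$. A {\bf test function} at $x$ is a smooth function $\varphi\ge\mu$ near $x$ with $\varphi(x)=\mu(x)$; this way of treating the inscribed radius comes from \cite{ALM}. Indices denote covariant derivatives in an orthonormal principal frame $v_1,v_2$ at $x$.

For $\sigma_1=\sigma_2=1$ the next lemma is the key computation of Brendle \cite{Br1} and of Andrews and Li \cite{AL}. We need the other choices when $H=0$.

\begin{lemma}\label{lem:twopoint}
Let $\varphi$ be a test function at a point $x$ with $\mu(x)>\lambda(x)$. Put $\Phi=H+\varphi$ and $b_i=\Phi-\kappa_i$, and define $\tau$ and $E_i$ at $x$ by
\[
\frac2\tau=1+\Phi^2+\sum_j\frac{\Phi_j^2}{b_j^2},\qquad
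E_i=\Phi_{ii}-\frac{2\Phi_i^2}{b_i}+\sum_j(\nabla_jA)_{ii}\frac{\Phi_j}{b_j}-b_i(1+\Phi\kappa_i).
\]
Then for all $\sigma_1,\sigma_2\in\R$ we have
\begin{equation}\label{eq:twopoint}
\sum_{i=1}^2\Bigl(\frac{b_i}{\tau}(\sigma_i-1)^2+\sigma_i^2E_i\Bigr)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
There is a point $y\ne x$ in $M\cap\partial B_x$, and $F(y)\neq F(x)$. For $(x',y')\in M\times M$ near $(x,y)$ the point $F(y')$ lies outside $f(B_{x'})$, because $f$ is injective near $\overline{B_x}$. Since $\Phi\ge\cot c$, it follows that
\[
Z(x',y')=\Phi(x')\bigl(1-\langle F(x'),F(y')\rangle\bigr)-\langle\nu(x'),F(y')\rangle\ge0,
\]
with equality at $(x,y)$. Put $\tau=1-\langle F(x),F(y)\rangle>0$ and $p_i=\langle v_i,F(y)\rangle$. The equations $Z=0$ and $Z_{x_i}=0$ read
\[
\langle\nu(x),F(y)\rangle=\tau\Phi,\qquad p_i=\tau\Phi_i/b_i .
\]
So $|F(y)|=1$ shows that $\tau$ has the stated value.

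The reflection of $\R^4$ which exchanges $F(x)$ and $F(y)$ preserves $f(B_x)$. It takes $v_j$ to $v_j'=v_j-\frac{p_j}\tau(F(y)-F(x))$, and these vectors form an orthonormal frame at $y$. In these frames the structure equations and the Codazzi equation give
\begin{align*}
Z_{x_ix_i}&=\tau\Phi_{ii}-2\Phi_ip_i+\sum\nolimits_j(\nabla_jA)_{ii}p_j+b_i(1-\tau-\tau\Phi\kappa_i)=b_i+\tau E_i,\\
Z_{x_iy_i}&=-\Phi_i\langle F(x),v_i'\rangle-b_i\langle v_i,v_i'\rangle=-b_i,\\
Z_{y_1y_1}+Z_{y_2y_2}&=2\Phi-2H=b_1+b_2 .
\end{align*}
Adding the values of the Hessian of $Z$ on $(\sigma_1v_1,v_1')$ and $(\sigma_2v_2,v_2')$ gives \eqref{eq:twopoint}.
\end{proof}

\begin{corollary}\label{cor:mu}
Every test function $\varphi$ at any point $x\in M$ satisfies at $x$
\begin{gather}
\Delta\log\varphi\ge2K+\frac{\mu-\lambda}{\mu+\lambda}\,|\nabla\log\varphi|^2+2H(\mu-\lambda),\label{eq:log}\\
2\varphi_1^2\le(\mu-\lambda)(\Delta\varphi-2K\mu).\label{eq:grad}
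\end{gather}
\end{corollary}

\begin{proof}
If $\mu(x)>\lambda(x)$, then \eqref{eq:twopoint} with $\sigma_1=\sigma_2=1$ reads
\[
\Delta\varphi\ge\frac{2\varphi_1^2}{\mu-\lambda}+\frac{2\varphi_2^2}{\mu+\lambda}+2K\mu+2H(\mu^2-\lambda^2),
\]
and both inequalities follow. If $\mu(x)=\lambda(x)$, then $\varphi$ touches $\lambda$ from above, and \eqref{eq:log} follows from \eqref{eq:simons}. Along the geodesic through $x$ with direction $v_1$, the function $Z(x,\cdot)$ is non-negative near $x$ and vanishes at $x$ together with two derivatives. So its third derivative $-(\nabla_1A)_{11}=-\varphi_1$ vanishes too. This is \eqref{eq:grad}.
\end{proof}

We also need a local version of Rosenberg's Lemma from \cite{KS}.

\begin{lemma}\label{lem:collar}
Let $m>0$, and let $\phi$ be a conformal immersion of the closed disc of radius $R=9/m$ into $M$. Assume that $e^\omega\ge m$ and $|\omega|+|d\omega|+|A|+|\nabla A|\le\Lambda$ on this disc. Then $\mu(\phi(0))\le C(m,\Lambda)$.
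\end{lemma}

\begin{proof}
The function $\psi=(1-|z|^2/R^2)^2$ satisfies $\psi_{tt}+\psi_{\theta\theta}+2m^2\psi>0$ on the closed disc. Hence $\Delta\psi+(2+|A|^2)\psi\ge c_0(m,\Lambda)>0$. Let $1/\epsilon$ be the maximum of $\psi\cot c$. It suffices to bound $\epsilon$ from below.

Put $\rho=\epsilon\psi$. If $\epsilon$ is small, then Lemma~\ref{lem:twopoint} applies at the maximum point, with $\Phi=1/\rho$. With constants depending only on $m$ and $\Lambda$ we have
\[
\rho^2/\tau=\tfrac12+O(\epsilon^2),\qquad \rho^2E_i=-\kappa_i-\rho_{ii}+(\kappa_i^2-1)\rho+O(\epsilon^2).
\]
Choose $\sigma_i=1+2\rho\kappa_i$ and multiply \eqref{eq:twopoint} by $\rho^2$. The result is
\[
2H+\Delta\rho+(2+|A|^2)\rho\le O(\epsilon^2).
\]
The left side is at least $c_0\epsilon$, so $\epsilon$ is bounded from below.
\end{proof}

\section{The conformal type of annular ends}\label{sec:type}

In this section $N$ is any mean convex domain, and $H$ need not be constant. We cut $N$ along minimal discs, and use the compact pieces to construct a Lipschitz holomorphic function on a given end. On a hyperbolic end this function would have to vary along distant minimal discs, and we show that it cannot. We say that a sequence of sets {\bf diverges} if it eventually leaves every compact subset of $N$.

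\subsection{Minimal discs}
We use three known results.
\begin{enumerate}
\item[{\sf(A)}] In a compact Riemannian 3-manifold whose boundary has $H\ge0$, every null-homotopic smooth Jordan curve in the boundary spans a smooth embedded minimal disc of least area. The disc lies in the boundary, or else meets it only along the curve and transversally (Meeks and Yau \cite{MY}).
\item[{\sf(B)}] Every point of a compact two-sided stable minimal surface immersed in $\Sp^3$ has intrinsic distance at most $\pi$ from the boundary (Schoen and Yau \cite{SY}, Gromov and Lawson \cite[\S10]{GL}).
\item[{\sf(C)}] On such a surface, the product of $|A|$ with the intrinsic distance from the boundary is bounded by a universal constant (Schoen \cite{Sch}).
\end{enumerate}

\begin{lemma}\label{lem:disc}
Let $\Gamma\subset M$ be a smooth Jordan curve which is null-homotopic in $N$. Then $\Gamma$ spans an embedded stable minimal disc $D$, which lies in $M$ or meets $M$ only along $\Gamma$ and transversally. All points of $D$ have intrinsic distance at most $\pi$ from $\Gamma$. If $\Gamma$ is divided into four consecutive sides, then for some point of $D$ this distance is attained on two opposite sides.
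\end{lemma}

\begin{proof}
Choose a smooth compact $N'\subset N$ which is a neighbourhood of a null-homotopy of $\Gamma$ and of $U=\{d(\cdot,\Gamma)\le4\pi\}$. Make $\partial N'$ mean convex by a conformal factor which equals one on $U$, has non-negative outward derivative, and has large outward derivative where $\partial N'$ differs from $M$. Let $D$ be given by {\sf(A)}. If a point of $D$ had $d$-distance $2\pi$ from $\Gamma$, then its intrinsic ball of radius $2\pi$ would lie in $U$ and miss $\Gamma$. This contradicts {\sf(B)}. So $D\subset U$, and {\sf(B)} applies to all of $D$.

Let $d_1,\dots,d_4$ be the intrinsic distances to the four sides. By the Poincar\'e--Miranda theorem, $d_1-d_3$ and $d_2-d_4$ have a common zero. This is the required point.
\end{proof}

The rounding of corners in the next lemma is a familiar device, see \cite{Gro}.

\begin{lemma}\label{lem:cut}
Suppose in addition that $N$ is simply connected and $D\not\subset M$. Then $D$ cuts $N$ into two pieces. Each becomes a simply connected mean convex domain after a modification in an arbitrarily small neighbourhood of $\Gamma$.
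\end{lemma}

\begin{proof}
The disc separates because $N$ is simply connected, and the pieces are simply connected by van Kampen's theorem. Near $\Gamma$ a piece is given by $\max(u_1,u_2)\le0$. Here $u_1,u_2$ are the signed distances from the two smoothly extended faces, and $du_1,du_2$ are independent.

Choose a smooth convex function $\chi$ with $\chi(s)=\max(s,0)$ for $|s|\ge1$, such that $\chi''$ is even and increases on $[-1,0]$. Then $\chi\le\chi'\le\chi''$ on $[-1,0]$. We replace the piece by $\{u\le0\}$, where $u=u_2+\delta\chi((u_1-u_2)/\delta)$. We have
\[
\nabla^2u=(1-\chi')\nabla^2u_2+\chi'\nabla^2u_1+\delta^{-1}\chi''(du_1-du_2)^2 .
\]
By symmetry it suffices to consider a new boundary point with $-\delta\le u_1-u_2\le0$. Its position and tangent plane differ by $O(\chi')$ from those of a point of the face $u_2=0$. So the trace of $\nabla^2u$ on its tangent plane is at least $-C\chi'+C^{-1}\delta^{-1}\chi''$, with $C$ independent of $\delta$. This is non-negative for small $\delta$.
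\end{proof}

\subsection{Holomorphic functions on the boundary}
The next lemma is again a maximum principle for a function of two points. The variations of the two points are coupled by means of a Lorentz metric.

\begin{lemma}\label{lem:lip}
Let $N$ be a compact mean convex domain. Let $w:M\to\C$ be smooth, and holomorphic outside a compact set $\mathcal K\neq\emptyset$. Then
\[
L:=\sup_{x\ne y\in M}\frac{|w(x)-w(y)|}{d(x,y)}=\sup_{x\in\mathcal K,\ y\in M\setminus\{x\}}\frac{|w(x)-w(y)|}{d(x,y)} .
\]
\end{lemma}

\begin{proof}
Suppose that the right side is smaller than $L$, and normalize $L=1$. The operator norm of $dw$ satisfies $\|dw\|\le1$, with strict inequality on $\mathcal K$.

Assume first that $\|dw_x\|=1$ for some $x$. Then $\beta=\log\|dw\|$ has a maximum at $x$, and $\Delta\beta=K$ near $x$. Let $\gamma_i$ be the geodesic of $M$ through $x$ in the $i$-th principal direction. Since $d\beta_x=0$, the plane curve $w\circ\gamma_i$ has zero acceleration at $0$. Its speed is $e^\beta$. Therefore
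\[
|w(\gamma_i(s))-w(\gamma_i(-s))|=2s\bigl(1+\tfrac16\beta_{ii}s^2+o(s^2)\bigr).
\]
We have $d(\gamma_i(s),\gamma_i(-s))\le2s$. If $\kappa_1(x)>0$, then for small $s$ the great circle chord from $\gamma_1(-s)$ to $\gamma_1(s)$ lies in $N$, and its length is $2s(1-\frac16\kappa_1^2s^2+o(s^2))$. In any case we get $\beta_{11}\le-\kappa_1^2$ and $\beta_{22}\le0$. Hence $0\ge K+\kappa_1^2=1+2H\kappa_1$. This is impossible, since $\kappa_1\ge H\ge0$.

So $\|dw\|<1$ everywhere, and the quotient stays away from $1$ near the diagonal. Among the pairs at which it equals $1$, choose $(x,y)$ with the least distance $\ell=d(x,y)$. Then $x,y\notin\mathcal K$. A shortest path from $x$ to $y$ meets $M$ only at its ends, since a further intersection would give a closer extremal pair. So it is a geodesic. It is transversal to $M$ at $x$. Otherwise moving $x$ by $\epsilon$ in the direction of the path would decrease $d(x,y)$ by $\epsilon+o(\epsilon)$, and this forces $\|dw_x\|\ge1$. The same holds at $y$.

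Let $T$ be the unit tangent of the geodesic, and identify its normal planes with $\R^2$ by parallel transport. We may assume $w(y)-w(x)=\ell$. Move $x$ and $y$ along geodesics of $M$ with velocities $X$ and $Y$. Extend this to a variation of the path whose normal part interpolates linearly between $X^\perp$ and $Y^\perp$. By transversality the varied paths lie in $N$, so their lengths are at least $|w(y)-w(x)|$. The first variation gives
\begin{equation}\label{eq:first}
\re dw(X)=\langle X,T\rangle,\qquad\re dw(Y)=\langle Y,T\rangle .
\end{equation}

Now let $X_1,X_2$ be orthogonal and of equal non-zero length, and likewise $Y_1,Y_2$. We add the second variations for $(X_1,Y_1)$ and $(X_2,Y_2)$. For the length, the boundary terms are negative multiples of $H(x)$ and $H(y)$, and the curvature term is strictly negative. For $|w(y)-w(x)|$, the Hessian terms vanish because $w$ is harmonic. Thus
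\begin{equation}\label{eq:second}
\frac1\ell\sum_k\bigl(\im dw(Y_k)-\im dw(X_k)\bigr)^2<\frac1\ell\sum_k|Y_k^\perp-X_k^\perp|^2 .
\end{equation}

Give $\R^2\times\R$ the Lorentz form $Q(\xi,s)=|\xi|^2-s^2$. Define $\Psi(X)=(X^\perp,\im dw(X))$ on both $T_xM$ and $T_yM$. By \eqref{eq:first} and the conformality of $dw$,
\[
Q(\Psi X)=|X|^2-|dw(X)|^2=(1-\|dw\|^2)|X|^2 .
\]
So $\Psi$ maps each of the two tangent planes conformally onto a spacelike plane. These planes share a unit vector $\xi$. Complete it to orthonormal bases $(\xi,\xi')$ and $(\xi,\xi'')$ of the two planes. The vectors $\xi',\xi''$ are spacelike unit vectors of the Lorentz plane $\xi^\perp$. After a change of sign their product is therefore at least $1$, and $Q(\xi'-\xi'')\le0$. The preimages of the two bases violate \eqref{eq:second}.
\end{proof}

\subsection{Parabolicity}

\begin{theorem}\label{thm:parabolic}
Every annular end of the boundary of a mean convex domain is conformally a punctured disc.
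\end{theorem}

\begin{proof}
\emph{Step 1. Reduction to a plane.} Let $E\cong\Sp^1\times[0,\infty)$ be the end, and let $\tilde E$ be a component of its preimage in the universal cover of $N$. Suppose that $\tilde E\cong\R\times[0,\infty)$. First choose $T$ so that $\Sp^1\times\{0\}$ and $\Sp^1\times\{T\}$ are far apart in $N$. Then choose $k$ so that $\{0\}\times[0,T]$ is far from its deck translate $\{k\}\times[0,T]$. After smoothing the corners of $[0,k]\times[0,T]$ we get a Jordan curve in which opposite sides have distance greater than $2\pi$. This contradicts Lemma~\ref{lem:disc}. So $\tilde E$ is a finite cover of $E$, and we may assume that $N$ is simply connected.

A distant essential circle in $E$ spans a disc as in Lemma~\ref{lem:disc}. The disc misses $\partial E$, and hence does not lie in $\partial N$. We cut along it by Lemma~\ref{lem:cut} and keep the piece containing the end. We may therefore assume that the boundary component $M$ containing the end is a plane. We suppose that there is a conformal diffeomorphism $\zeta:M\to\D$ onto the unit disc, and derive a contradiction.

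Cut $N$ along discs spanning the circles $|\zeta|=r_j$ with $r_j\to1$. Let $N_j$ be the rounded piece containing the point $\zeta=0$. One component of $\partial N_j$ is a sphere. There is no other component, since a shortest geodesic from the sphere to the other components would have a negative second variation (Frankel's argument \cite{Fra}). As $c\le\frac\pi2$, the domain $N_j$ is compact. The discs diverge, so every compact subset of $N$ lies in $N_j$ for large $j$. In particular $\partial N=M$.

\emph{Step 2. A holomorphic function.} Let $u_j:\partial N_j\to\C\cup\{\infty\}$ be the conformal diffeomorphism with $u_j=\zeta^{-1}+O(\zeta)$ at $\zeta=0$. A function with this expansion which is univalent on $|\zeta|<r$ omits only values of modulus at most $2/r$, see \cite[Chapter~1]{Pom}. So for large $j$ we have $|u_j|\le2/r$ outside $\{|\zeta|<r\}$. A subsequence converges to a univalent function $u$ on $M$. The set $\mathcal X$ of values omitted by $u$ is compact. It has more than one point by Liouville's theorem.

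Fix a cutoff function $\chi$ which vanishes on $|\zeta|\le\frac14$ and equals one outside $|\zeta|<\frac12$. The functions $w_j=\chi u_j$ are uniformly bounded and holomorphic outside $\mathcal K=\{\frac14\le|\zeta|\le\frac12\}$. They converge smoothly on compact sets to $w=\chi u$. Hence the right side in Lemma~\ref{lem:lip}, applied to $N_j$ and $w_j$, is bounded independently of $j$. In the limit we get a constant $L$ with
\begin{equation}\label{eq:w}
|w(x)-w(y)|\le L\,d(x,y)\quad\mbox{for }x,y\in M,\qquad\mbox{and}\qquad\int_M|dw|^2<\infty .
\end{equation}
The integral is finite because $w$ is bounded and univalent outside a compact set.

Let $\hat w_j$ be the harmonic extension of $w_j$ to $N_j$. As in Choi and Wang \cite{CW} we use Reilly's formula \cite{Rei}. For a real harmonic function $v$ with outward derivative $v'$ it reads
\[
\int_{N_j}\bigl(|\nabla^2v|^2+2|\nabla v|^2\bigr)=-\int_{\partial N_j}\bigl(2v'\Delta^\partial v+2Hv'^2+A(\nabla^\partial v,\nabla^\partial v)\bigr).
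\]
We add these formulas for $\re\hat w_j$ and $\im\hat w_j$; compare the use of conjugate pairs by Ros \cite{Ros}. Outside $\mathcal K$ the two tangential gradients are orthogonal and of equal length, so the terms with $A$ add up to $2H\|dw_j\|^2\ge0$. The functions $\Delta^\partial v$ are supported in $\mathcal K$. They have extensions $\psi$ with fixed compact support and uniformly bounded gradients, and $\int_{\partial N_j}v'\Delta^\partial v=\int_{N_j}\langle\nabla v,\nabla\psi\rangle$. Hence $\|\nabla\hat w_j\|_{L^2}^2\le C\|\nabla\hat w_j\|_{L^2}+C$.

A subsequence therefore converges, smoothly on compact subsets of $N$, to a harmonic extension $\hat w$ of $w$ with finite Dirichlet integral. Let $\Pi:N\to M$ be the nearest point projection, which is defined almost everywhere. Since $H\ge0$, the Jacobian of the normal exponential map is non-increasing along each normal geodesic up to the cut locus. The Cauchy--Schwarz inequality along these geodesics gives
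\begin{equation}\label{eq:what}
\int_N|\hat w-w\circ\Pi|^2\le\frac{\pi^2}4\int_N|\nabla\hat w|^2<\infty .
\end{equation}

\emph{Step 3. Distant minimal discs.} Let $2\delta$ be the diameter of $\mathcal X$, and choose two points of $\mathcal X$ realizing it. On the line through them take the two half-open unit segments which point away from $\mathcal X$. Their preimages under $u$ are disjoint proper arcs in $M$. Join these arcs by subarcs of two circles $|\zeta|=\mathrm{const}$ which are far out and far apart, and smooth the corners. We obtain a divergent sequence of Jordan curves $\Gamma_n$ with four sides. The values of $w$ on the first side differ from those on the third by at least $\delta$. The second and fourth sides have distance greater than $2\pi$.

Let $D_n$ be the discs of Lemma~\ref{lem:disc}. There is a point $p_n\in D_n$ whose intrinsic distance $s_n\le\pi$ from $\Gamma_n$ is attained at points $x_n,x_n'$ of the first and third side. Thus
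\begin{equation}\label{eq:delta}
|w(x_n)-w(x_n')|\ge\delta ,
\end{equation}
and $s_n\ge\delta/(2L)$ by \eqref{eq:w}. Put $\epsilon=\delta/(20L)$.

By {\sf(C)}, a subsequence of the open intrinsic balls of radius $s_n$ about $p_n$ converges to a connected minimal surface $S$ immersed in $\Sp^3$. This means that there are embeddings $\iota_n$ of an exhaustion of $S$ into $D_n$ such that $f\circ\iota_n$ converges smoothly to the immersion of $S$. Following the shortest paths from $p_n$ to $x_n$ and to $x_n'$, we find $y_0,y_0'\in S$ such that for large $n$
\begin{equation}\label{eq:near}
d(\iota_n(y_0),x_n)\le2\epsilon,\qquad d(\iota_n(y_0'),x_n')\le2\epsilon .
\end{equation}

Assume for now that $D_n\not\subset M$ for all $n$, and choose converging unit normals of the $D_n$. Let $t\mapsto G_n(y,t)$ be the normal geodesic in $N$ starting at $\iota_n(y)$. Let $h_n(y)\in(0,\infty]$ be the first time at which it meets $M$. The function $h_n$ is lower semicontinuous. Locally in $y$ and for small $t$, the maps $f\circ G_n$ are restrictions of smoothly converging Fermi coordinates of $\Sp^3$.

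Suppose that a smooth function touches $h_n$ from below at $y$, within the range of these coordinates. Its graph lies in $N$ near $y$ and meets $M$, so it is tangent to $M$. Hence the geodesic $G_n(y,\cdot)$ hits $M$ transversally, and $h_n$ is smooth near $y$. Mean convexity gives at $y$
\begin{equation}\label{eq:super}
\sum_{i,j} a_n^{ij}(y,h_n,\nabla h_n)\,\partial_i\partial_jh_n+b_n(y,h_n,\nabla h_n)\le0 .
\end{equation}
The left side is the mean curvature operator of normal graphs over $D_n$. Its coefficients converge smoothly, $a_n^{ij}(y,0,0)$ is the inverse metric, and $b_n(y,0,0)=0$.

After passing to a subsequence, the epigraphs of the $h_n$ converge to the epigraph of a lower semicontinuous function $h:S\to[0,\infty]$. That is, $h(y)\le\liminf h_n(y_n)$ whenever $y_n\to y$, and $h_n(y_n)\to h(y)$ for some such sequence. By \eqref{eq:super}, where $h$ is small it is a viscosity supersolution of the minimal surface equation over $S$. The zero function is a solution. Hopf's barrier proof of the strong maximum principle only uses functions touching from below. It shows that $h>0$ everywhere or $h\equiv0$.

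\emph{Step 4. The case $h>0$.} Let $\Omega\Subset S$ be a connected neighbourhood of $y_0$ and $y_0'$. For some $t_0\in(0,\epsilon)$ and large $n$, the map $G_n$ sends $\Omega\times(0,2t_0)$ into the interior of $N$, and $f\circ G_n$ converges there to a local diffeomorphism. The images of the $G_n$ diverge. By \eqref{eq:what} and interior estimates for harmonic functions, the gradients of $\hat w\circ G_n$ tend to zero locally uniformly.

By \eqref{eq:what} again, there are points $q_n,q_n'$, whose distances from $G_n(y_0,t_0)$ and $G_n(y_0',t_0)$ tend to zero, at which $\hat w-w\circ\Pi$ tends to zero. So $w(\Pi q_n)-w(\Pi q_n')\to0$. By \eqref{eq:near} we have $d(q_n,x_n)\le4\epsilon$ for large $n$, and hence $d(\Pi q_n,x_n)\le8\epsilon$. The same holds for $q_n'$ and $x_n'$. Now \eqref{eq:w} and \eqref{eq:delta} give $\delta\le16L\epsilon$, a contradiction.

\emph{Step 5. The case $h\equiv0$.} Extend $w$ to a bounded $2L$-Lipschitz function $\tilde w$ on $N$. A subsequence of $\tilde w\circ\iota_n$ converges locally uniformly to a function $w_\infty$ on $S$. We claim that $w_\infty$ is constant. Then \eqref{eq:delta} and \eqref{eq:near} give the contradiction $\delta\le8L\epsilon$.

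We use the Alexandrov--Bakelman--Pucci method of sliding paraboloids, compare \cite{Sav}. Identify a small closed disc in $S$ conformally with $\overline\D$. For $y,v\in\overline\D$ put
\[
m_n(v)=\min_{y\in\overline\D}\bigl(h_n(y)+\tfrac12|y-v|^2\bigr),\qquad k_n(y)=\max_{v\in\overline\D}\bigl(m_n(v)-\tfrac12|y-v|^2\bigr).
\]
These functions are $2$-Lipschitz, and $0\le k_n\le h_n$. They tend to zero uniformly because $h\equiv0$. Let $C_n$ be the set of $y\in\D$ at which the minimum is attained for some $v$. At such a point $h_n$ is smooth, and uniformly in $y$ we have
\[
h_n=k_n=o(1),\qquad\nabla h_n=v-y=o(1),\qquad \mathrm{Id}+\nabla^2h_n\ge0 .
\]
As the coordinate is conformal, \eqref{eq:super} gives $\operatorname{tr}(\mathrm{Id}+\nabla^2h_n)\le2+o(1)$ on $C_n$. Hence $\det(\mathrm{Id}+\nabla^2h_n)\le1+o(1)$ there. The image of $C_n$ under $y\mapsto y+\nabla h_n(y)$ contains a disc of radius $1-o(1)$. By the area formula $|\D\setminus C_n|\to0$.

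The maps $T_n(y)=G_n(y,k_n(y))$ from $\D$ to $N$ are injective and uniformly Lipschitz. On $C_n$ they agree with local parametrizations of $M$ whose metrics are uniformly equivalent to the Euclidean one. Lipschitz functions which agree on a set have the same gradient almost everywhere on it. Therefore
\[
\int_\D|\nabla(\tilde w\circ T_n)|^2\le C\,|\D\setminus C_n|+C\int_{T_n(C_n)}|dw|^2 .
\]
The sets $T_n(C_n)\subset M$ diverge, so the right side tends to zero by \eqref{eq:w}. Since $\tilde w\circ T_n\to w_\infty$ uniformly, the claim follows.

Finally, suppose that $D_n\subset M$ for infinitely many $n$. Then the claim follows directly from \eqref{eq:w}, and we reach the same contradiction.
\end{proof}

\section{Limits of conformal parametrizations}\label{sec:limits}

From now on $M$ is a one-sided Alexandrov embedded \cmc\ surface which is not a round sphere. In this section we determine the limits of large conformal discs and long conformal annuli in $M$.

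Let $\Sigma$ be $\C$ or $\C/2\pi i\Z$. Let $\phi_n:\Omega_n\to M$ be \emph{injective} holomorphic maps, defined on discs or on finite cylinders which exhaust $\Sigma$. We denote by $F_n=f\circ\phi_n$, $\omega_n$, $q_n$, $\lambda_n$, $\mu_n$ and so on the pulled back quantities. We make two assumptions:
\begin{enumerate}
\item[{\sf(D)}] The conformal factors $e^{\omega_n}$ are uniformly bounded.
\item[{\sf(E)}] If $\Sigma$ is the cylinder, then the flux of $F_n$ along the $\theta$-circles is independent of $n$.
\end{enumerate}
The flat Laplacian of $F_n$ is a polynomial in $F_n$ and $dF_n$. So by {\sf(D)} all derivatives of $F_n$ are uniformly bounded at distance at least one from $\partial\Omega_n$. We pass to a subsequence which converges smoothly on compact sets. In this section $F$ denotes the limit, and quantities without an index refer to it. All derivatives of $F$ are bounded. The $q_n$ converge to a bounded holomorphic function, that is, to a constant $q$.

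We assume that $F$ is not constant. Since $|F_{z\bar z}|\le C|F_z|$, the zeroes of $dF$ are isolated \cite{HW}. Let $\Sigma^*$ be their complement. The following lemma is the only place where injectivity is used.

\begin{lemma}\label{lem:overlap}
Suppose that $\mu_n\to\lambda$ locally uniformly on $\Sigma^*$. Let $\Gamma\subset\Sigma^*$ be a compact connected set on which $P=\kappa_1F+\nu$ is constant. Then $F$ is injective on $\Gamma$. Moreover, for large $n$ and all $z,z'\in\Gamma$ we have $F_n(z')\notin f(B_{\phi_n(z)})$.
\end{lemma}

\begin{proof}
Let $p_n(z)\in N$ and $c_n(z)$ be the centre and the radius of $B_{\phi_n(z)}$. Then $c_n\to\arccot\kappa_1$ and $f\circ p_n\to P/|P|$ locally uniformly. Choose $\epsilon>0$ and a connected neighbourhood $U$ of $\Gamma$ such that, for large $n$, we have $c_n>2\epsilon$ on $U$ and $f(p_n(U))$ has diameter less than $\epsilon$.

On an inscribed ball, $f$ preserves the distance from the centre. So for $z\in U$ the connected set $p_n(U)$ does not meet the sphere of radius $\epsilon$ about $p_n(z)$. It follows that $p_n(z)\in B_{\phi_n(z')}$ for all $z,z'\in U$. By convexity of this ball, $p_n(z)$ is joined to $\phi_n(z')$ by a geodesic which meets $M$ only at its end, and which $f$ maps to a shortest geodesic of $\Sp^3$. Its length is at least $c_n(z)$. This proves the second assertion.

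Fix $z$, and let $\xi_n(z')$ be the direction in $\Sp^3$ from $f(p_n(z))$ to $F_n(z')$. We have just seen that $\phi_n(z')$ is the first point of $M$ on the geodesic from $p_n(z)$ with this direction. As $\phi_n$ is injective, so is $\xi_n$ on $U$. The maps $\xi_n$ converge smoothly to the direction $\xi$ from the constant value of $P/|P|$ on $\Gamma$ to $F$. At points of $\Gamma$ the corresponding geodesics are orthogonal to $F$, so $\xi$ is a local diffeomorphism there. If $F$ took the same value at two points of $\Gamma$, then so would $\xi$, and $\xi_n$ would not be injective for large $n$.
\end{proof}

\begin{lemma}\label{lem:nosphere}
The constant $q$ is not zero.
\end{lemma}

\begin{proof}
Suppose that $q=0$. Then $\lambda=0$, the vector $P=HF+\nu$ is constant on $\Sigma^*$, and $F$ is a holomorphic map into a round sphere $S$ of curvature $K=1+H^2$.

We first show that $\mu_n\to0$. The surface $\Sigma^*$ is parabolic. So every sufficiently large smooth connected domain $\Omega\Subset\Sigma^*$ has first Dirichlet eigenvalue less than $\frac12$ for the metric $g$, and hence for $g_n$ when $n$ is large. Let $\psi_n$ be the positive first eigenfunction for $g_n$ with maximum $1$. Let $z_n\in\Omega$ be a maximum point of $\psi_n^2\mu_n$. Then a multiple $\varphi$ of $\psi_n^{-2}$ is a test function at $z_n$, and $\Delta\log\varphi<1+\frac12|\nabla\log\varphi|^2$. Since $K_n\to K\geq1$, inequality \eqref{eq:log} gives for large $n$
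\begin{equation}\label{eq:three}
\mu_n(z_n)<3\lambda_n(z_n).
\end{equation}
Hence $\psi_n^2\mu_n\le3\max_{\overline\Omega}\lambda_n\to0$. The $\psi_n$ converge to a positive function on $\Omega$, and $\Omega$ may be taken arbitrarily large. So $\mu_n\to0$ locally uniformly on $\Sigma^*$.

By Lemma~\ref{lem:overlap} the map $F$ is injective on $\Sigma^*$. So it has no branch points, and it identifies $\Sigma$ with $S$ minus one or two points. Closed curves in $S$ have zero flux. By {\sf(E)} all fluxes of all $F_n$ vanish.

Now fix one $\Omega$, and assume that $z_n\to z_*$. Put $\epsilon_n=\mu_n(z_n)$ and
\[
\Phi_n=H+\epsilon_n,\qquad P_n=\Phi_nF_n(z_n)+\nu_n(z_n),\qquad Z_n=\Phi_n-\langle P_n,F_n\rangle .
\]
Then $Z_n(z_n)=0$, and $Z_n\to0$ smoothly. On any given compact set $Z_n\ge0$ for large $n$, by Lemma~\ref{lem:overlap}. The function $W_n=\langle P_n,\nu_n\rangle$ tends to $1$. Expanding $|P_n|^2=1+\Phi_n^2$ in the moving frame gives $W_n^2=1+2\Phi_nZ_n-Z_n^2-|\nabla Z_n|^2$. Therefore
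\[
\Delta Z_n=2\langle P_n,F_n-H\nu_n\rangle=2\epsilon_n-2Z_n-2H\,\frac{2\Phi_nZ_n-Z_n^2-|\nabla Z_n|^2}{1+W_n}.
\]
We read this as a linear equation for $Z_n$ with smoothly converging coefficients and source term $2\epsilon_n$. By the Harnack inequality and Schauder estimates, a subsequence of $Z_n/\epsilon_n$ converges smoothly to a function $u\ge0$ on $\Sigma$ with $\Delta u+2Ku=2$. At $z_n$ the Hessian of $Z_n$ has the eigenvalues $\epsilon_n\pm\lambda_n(z_n)$. By \eqref{eq:three}, the eigenvalues of $\nabla^2u(z_*)$ differ by at least $\frac23$.

Let $\xi\in S$ be a puncture, and let $\gamma$ be a small circle around it. Contracting the vanishing flux of $F_n$ along $\gamma$ with $P_n$ gives
\[
\int_\gamma\Bigl(\tfrac12\Delta Z_n\,\partial_\eta F_n+\partial_\eta Z_n\,(F_n-H\nu_n)\Bigr)=0 .
\]
Put $v=u-1/K$ and $Y=F-H\nu$. The map $Y$ is smooth and nowhere zero on $S$, with $dY=K\,dF$ and $\Delta Y+2KY=0$. Dividing by $\epsilon_n$ and passing to the limit, we obtain
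\[
\int_\gamma(Y\partial_\eta v-v\,\partial_\eta Y)=0 .
\]
Near $\xi$ we have $u\ge0$ and $\Delta u\le2$. So $u$ differs by a smooth function from a superharmonic function which is bounded below, and the latter extends superharmonically across $\xi$. Thus $\Delta v+2Kv=b\,\delta_\xi$ near $\xi$ in the sense of distributions, for some $b\in\R$. By Green's formula the last integral is $\pm bY(\xi)$, so $b=0$.

Hence $v$ solves $\Delta v+2Kv=0$ on all of $S$. It is a first spherical harmonic, and its Hessian is a multiple of the metric. This contradicts what we found at $z_*$.
\end{proof}

\begin{proposition}\label{prop:limit}
If {\sf(D)} and {\sf(E)} hold and the limit $F$ is not constant, then $\Sigma=\C/2\pi i\Z$. Up to an isometry, $F$ is a Delaunay cylinder of the form \eqref{eq:standard} in the given coordinate.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:nosphere} and \eqref{eq:q}, the factor $e^\omega$ is bounded away from zero. So $\Sigma^*=\Sigma$, and $\lambda$ lies between two positive constants. We apply Lemma~\ref{lem:collar} to discs in the universal cover of $\Sigma$. It shows that the upper semicontinuous function
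\[
\bar\mu(z)=\limsup_{n\to\infty,\ z'\to z}\mu_n(z')\ \ge\ \lambda(z)
\]
is bounded. Let a smooth function $\varphi$ touch $\bar\mu$ from above at $z_0$. Along a subsequence there are $z_n\to z_0$ and $\delta_n\to0$ such that $\varphi+|z-z_0|^4+\delta_n$ is a test function for $\mu_n$ at $z_n$. Hence Lemma~\ref{lem:twopoint} and Corollary~\ref{cor:mu} hold for $\bar\mu$.

By \eqref{eq:log} and \eqref{eq:simons}, the bounded function $\log(\bar\mu/\lambda)$ is subharmonic on $\Sigma$. So $\bar\mu=k\lambda$ with a constant $k\ge1$. In particular $\bar\mu$ is smooth, and is its own test function.

Suppose that $k>1$. Then \eqref{eq:log} and \eqref{eq:simons} show that $H=0$ and that $\lambda$ is constant. So $K=0$, $\lambda=1$ and $\nabla A=0$. In Lemma~\ref{lem:twopoint} we then have $\Phi=k$ and $E_2=-E_1=k^2-1$. Inequality \eqref{eq:twopoint} fails for $\sigma_2=1$ and $\sigma_1$ slightly larger than $1$.

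Thus $k=1$, and $\mu_n\to\lambda$ locally uniformly. By \eqref{eq:grad}, $\lambda$ is constant along the curvature lines of $\kappa_1$. By Lemma~\ref{lem:delaunay}, the lift of $F$ to $\C$ has the form \eqref{eq:standard} in a coordinate $z/b$ with $b\in\C\setminus\{0\}$. The vector $P$ is constant on the segment from $0$ to $2\pi ib$, and $F$ takes the same value at both ends. By Lemma~\ref{lem:overlap} the two ends coincide in $\Sigma$. So $\Sigma$ is the cylinder and $b\in\Z$. Since $F$ has the period $2\pi i$, also $1/b\in\Z$. Hence $b=\pm1$, and the sign can be absorbed into the isometry.
\end{proof}

\section{One-sided Alexandrov embedded cmc ends and cylinders}\label{sec:class}

We now apply the two preceding sections to an annular end of $M$. We first identify the limits of its translates and then prove exponential convergence, in analogy with \cite{KKS}. The classification of cylinders needs only the first step. We write again $F=f|_M$. By Theorem~\ref{thm:parabolic}, an annular end is conformally $\{t\ge0\}\subset\C/2\pi i\Z$.

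\begin{proposition}\label{prop:end}
On an annular end $e^\omega$ is bounded, and $q$ tends to a limit $q_0\ne0$ as $t\to\infty$. For every sequence $t_n\to\infty$, a subsequence of the translates $F(\cdot+t_n)$ converges smoothly to a Delaunay cylinder, parametrized as in \eqref{eq:standard} up to isometry. All these limits have weight $|q_0|$ and the same axis. The flux of the end is $2\pi|q_0|$ times a unit bivector of the plane spanned by this axis.
\end{proposition}

\begin{proof}
Suppose that $e^{\omega(z_n)}\to\infty$ for some points $z_n$. We rescale in the usual way. Let $z_n'$ maximize $(1-|z-z_n|)e^{\omega(z)}$ on $|z-z_n|\le1$. Put $\epsilon_n=e^{-\omega(z_n')}$ and $R_n=(1-|z_n'-z_n|)/(2\epsilon_n)$. Then $R_n\to\infty$. The maps $z\mapsto z_n'+\epsilon_nz$ are injective on $|z|<R_n$. Their conformal factors are at most $2$, and equal to $1$ at the origin. This contradicts Proposition~\ref{prop:limit} for $\Sigma=\C$.

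So $e^\omega$ is bounded, and hence so are all derivatives of $F$. The bounded holomorphic function $q$ has a limit $q_0$. The translates of $F$ satisfy {\sf(D)} and {\sf(E)}.

Suppose that all limits of translates are constant, so that $e^\omega\to0$. Put $\Theta(t)=\int|F_\theta|^2d\theta$. We have $|F_{tt}+F_{\theta\theta}|\le C|F_\theta|^2$. So Wirtinger's inequality gives for large $t$
\[
\Theta''=2\int\bigl(|F_{t\theta}|^2+|F_{\theta\theta}|^2-\langle F_{\theta\theta},F_{tt}+F_{\theta\theta}\rangle\bigr)\,d\theta\ge\Theta .
\]
Since $\Theta$ is bounded, it decays exponentially. As $|F_t|=|F_\theta|$, some ray $\theta=\mathrm{const}$ has finite length. This contradicts completeness.

So some limit is not constant, and $q_0\ne0$ by Lemma~\ref{lem:nosphere}. By \eqref{eq:q} no limit is then constant, and Proposition~\ref{prop:limit} applies to all of them. They all have the flux of the end, which determines the axis by Lemma~\ref{lem:delaunay}~(ii).
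\end{proof}

\begin{theorem}\label{thm:ends}
Every annular end of a one-sided Alexandrov embedded \cmc\ surface in $\Sp^3$ converges exponentially to a Delaunay cylinder. More precisely, after an isometry and the removal of a relatively compact set, the end is a graph $\alpha=\alpha(s,\vartheta)$ over $[s_0,\infty)\times\R/2\pi\Z$. There are a Delaunay cylinder $\alpha=\alpha_D(s)$ and $\delta>0$ such that $\alpha-\alpha_D$ and all its derivatives are $O(e^{-\delta s})$.
\end{theorem}

\begin{proof}
We use the coordinates $(\alpha,\vartheta,s)$ about the axis of Proposition~\ref{prop:end}, and put $a=|q_0|$. On distant bands $|t-T|\le1$, the map $(t,\theta)\mapsto(s,\vartheta)$ is $C^1$-close to a map $(s(t),\pm\theta+\mathrm{const})$ with $|s'|\ge a$. So $s$ has a real-valued branch, which we may assume to tend to $+\infty$. Over large $s$ this map is a proper local diffeomorphism of degree $\pm1$. Hence the end is eventually a graph, with bounded derivatives.

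Consider the Jacobi field $u=\langle\partial_\vartheta,\nu\rangle$. We have $u=\beta\,\alpha_\vartheta$, where $\beta=-\langle\partial_\alpha,\nu\rangle$ lies between two positive constants. By Proposition~\ref{prop:end}, $u$ and its derivatives tend to zero. If $u_X$ is the normal component of any Killing field $X$, then
\begin{equation}\label{eq:orth}
\int_{t=\mathrm{const}}(u\,\partial_tu_X-u_X\partial_tu)\,d\theta=0,\qquad\int_{s=\mathrm{const}}\frac u\beta\,d\vartheta=0 .
\end{equation}
Indeed the first integral is independent of $t$ by \eqref{eq:jacobi} and tends to zero, and the second is $\int\alpha_\vartheta\,d\vartheta$.

Put $m(T)=\sup_{t\ge T}|u|$. We claim that for some $T_0$ we have $m(T+T_0)\le\frac12m(T)$ for all $T\ge T_0$. Otherwise there are $T_n\ge n$ with $m(T_n+n)>\frac12m(T_n)$. Choose $t_n\ge T_n+n$ such that $|u|$ attains the value $m(T_n+n)$ on the circle $t=t_n$. A subsequence of $u(\cdot+t_n)/m(T_n+n)$ converges to a bounded solution $v\not\equiv0$ of \eqref{eq:jacobi} on an entire Delaunay cylinder. It satisfies \eqref{eq:orth}.

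The Fourier coefficients of $v$ solve $v_k''=(k^2-V)v_k$. For $|k|\ge2$, Lemma~\ref{lem:delaunay}~(i) gives $(|v_k|^2)''\ge4|v_k|^2$, so the bounded function $v_k$ vanishes. By Lemma~\ref{lem:delaunay}~(iii) and the first identity in \eqref{eq:orth}, the functions $v_{\pm1}$ have zero Wronskian with all solutions of their equation. So they vanish. The second identity gives $v_0=0$. This contradiction proves the claim.

Thus $u$ decays exponentially. By elliptic estimates so do $\alpha_\vartheta$ and its derivatives. Therefore $\bar\alpha(s)=\alpha(s,0)$ solves $\bar\alpha''=G(\bar\alpha,\bar\alpha')+O(e^{-2\delta s})$ for some $\delta>0$. The function $I(\bar\alpha,\bar\alpha')$ tends to $a$ and has derivative $O(e^{-2\delta s})$. So it equals $a+O(e^{-2\delta s})$.

If $a=a_H$, then $(\bar\alpha,\bar\alpha')$ is within $O(e^{-\delta s})$ of the equilibrium, because the maximum of $I$ is non-degenerate. If $a<a_H$, we use coordinates $(I,\chi)$ near the periodic orbit in which the unperturbed equation reads $I'=0$, $\chi'=\varpi(I)$. Along $\bar\alpha$ we get $\chi'=\varpi(a)+O(e^{-2\delta s})$, and so $\chi=\varpi(a)s+\mathrm{const}+O(e^{-2\delta s})$. In both cases $(\bar\alpha,\bar\alpha')$ is exponentially close to a solution with $I=a$. The higher derivatives are controlled by differentiating the equation.
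\end{proof}

\begin{theorem}\label{thm:main}
Let $f:N\to\Sp^3$ be a one-sided Alexandrov embedding whose boundary $M$ has constant mean curvature and is diffeomorphic to $\Sp^1\times\R$. Then $M$ is a Delaunay cylinder. In particular it is a surface of revolution, and of finite type.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:parabolic}, $M$ is conformally $\C/2\pi i\Z$. By Proposition~\ref{prop:end}, applied to both ends, $e^\omega$ is bounded. Now apply Proposition~\ref{prop:limit} to the inclusions of the cylinders $|t|<n$.
\end{proof}

By \cite[Theorem~1]{HKS} the manifold $N$ is then diffeomorphic to $\overline\D\times\R$. For other topological types we obtain the following.

\begin{corollary}\label{cor:finite}
A non-compact one-sided Alexandrov embedded \cmc\ surface of finite topology in $\Sp^3$ has bounded curvature and linear area growth. It is conformally a compact Riemann surface with $k\ge2$ punctures. If $k=2$, then the two ends have the same axis and the same weight. In particular, the round spheres are the only simply connected one-sided Alexandrov embedded \cmc\ surfaces in $\Sp^3$.
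\end{corollary}

\begin{proof}
Outside a compact set the surface consists of $k$ annular ends, and Theorems~\ref{thm:parabolic} and~\ref{thm:ends} apply to each. Their boundary circles together bound, so their fluxes add up to zero. By Proposition~\ref{prop:end} each flux is non-zero, and it determines the axis and the weight. This excludes $k=1$ and settles $k=2$. A simply connected example is therefore compact, and its Hopf differential vanishes.
\end{proof}

\begin{remark}\label{rem:sign}
Theorem~\ref{thm:main} fails without the sign condition on $H$, as the well-known helicoidal surfaces show. Let $\frac\pi3<\alpha_0<\frac\pi2$ and $H=\cot2\alpha_0<-1/\sqrt3$. Consider graphs $\alpha=\alpha_0+v(2\vartheta+bs)$ with $v$ even and $2\pi$-periodic. The \cmc\ equation has the linearization
\[
(4\cos^2\alpha_0+b^2\sin^2\alpha_0)\,v''+v=0
\]
at $v=0$. The coefficient of $v''$ crosses the value $1$ transversally at some $b\in(0,2)$. By bifurcation from a simple eigenvalue \cite{CR} there are small non-constant solutions $v$ for nearby $b$. These \cmc\ cylinders bound the complete immersed solid cylinders below the graphs, and they are invariant under the screw motion $b\,\partial_\vartheta-2\,\partial_s$. If one of them were also rotational, then its principal curvatures would be constant. It would cover a flat torus about the axis of the screw motion, and $v$ would be constant.
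\end{remark}

\end{document}
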